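\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[paper=letterpaper,margin=.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\e}{\epsilon}
\newcommand{\htk}{\mathsf{q}}
\newcommand{\para}{\mathsf{p}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Large deviations of the multi-layer SHE]{Large deviations and Lyapunov exponents of the multi-layer Stochastic Heat Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

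\begin{abstract}
We prove a spacetime large deviation principle for the multi-layer Stochastic Heat Equation (SHE) under the hyperbolic scaling, jointly in the number of non-intersecting paths and in all of their endpoints. The rate function is explicit: every deviation is produced by a network of lanes, each lane carries one path, and the costs of the lanes add up. We also obtain the large deviation principle for the entire KPZ line ensemble, and the joint Lyapunov exponents of all layers for arbitrary real powers and spacetime points. For the upper bound, we combine a Gaussian convexity with the Gibbs property to find the cost of several lanes at one location. For the lower bound, we pull the lanes apart and apply a majorization argument.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Stochastic Heat Equation (SHE) on the line,
\[
\partial_t Z=\tfrac12\partial_{xx}Z+\xi Z,
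\]
driven by a white noise $\xi$ on $\RR^2$. Its fundamental solution $Z(s,x;t,y)$ is the partition function of a directed polymer from $(s,x)$ to $(t,y)$, and $\log Z$ solves the Kardar--Parisi--Zhang (KPZ) equation. O'Connell and Warren \cite{OW16} extended it to the \emph{multi-layer SHE}, which consists of the partition functions of any number of non-intersecting polymers in the same noise.

We recall the construction. Put $\Lambda_k:=\{\vec x\in\RR^k:x_1\le\dots\le x_k\}$ and
\[
U_k:=\{u=(s,\vec x;t,\vec y):s<t,\ \vec x,\vec y\in\Lambda_k\},\qquad U:=\bigsqcup_{k\ge1}U_k,\qquad |u|:=t-s.
\]
Let $\bP_u$ be the law of $k$ non-intersecting Brownian bridges $X=(X_1,\dots,X_k)$ from $(s,\vec x)$ to $(t,\vec y)$, defined by continuity when endpoints coincide. For a set $A$ of paths, let $\sr_n^{u,A}(\vec r,\cdot)$ be the density of the measure $\sum_{i_1,\dots,i_n}\bP_u\big(A\cap\{(X_{i_1}(r_1),\dots,X_{i_n}(r_n))\in\cdot\}\big)$, and set
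\begin{equation}\label{eq:chaos}
W(u;A):=\bP_u(A)+\sum_{n\ge1}\int_{s<r_1<\dots<r_n<t}\int_{\RR^n}\sr_n^{u,A}(\vec r,\vec z)\prod_{i=1}^n\xi(dr_i\,dz_i).
\end{equation}
We omit $A$ when it is the set of all paths. The field $W$ has a continuous positive version on $U$ (see \cite{LW20} and Lemma \ref{lem:sup}). With $\htk(t,x):=(2\pi t)^{-1/2}e^{-x^2/2t}$, define
\[
Z(u):=W(u)\prod_{i=1}^k\htk(t-s,y_i-x_i),\qquad Z_k(t,x):=Z\big(0,(0,\dots,0);t,(x,\dots,x)\big),\qquad Z_0:=1.
\]
On $U_1$ this is the fundamental solution. When the $x_i$ are distinct and the $y_i$ are distinct, we have the Karlin--McGregor formula \cite{OW16}
\begin{equation}\label{eq:KM}
\det[Z(s,x_i;t,y_j)]_{i,j=1}^k=W(u)\det[\htk(t-s,y_j-x_i)]_{i,j=1}^k.
\end{equation}
Up to additive constants, the curves $\log(Z_j/Z_{j-1})(t,\cdot)$ form the KPZ line ensemble \cite{CH16,Nic21}.

\subsection{Main result}
We use the hyperbolic scaling, which multiplies all coordinates by $T$. For $u\in U_k$, let
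\[
\para(u):=-\frac{|\vec y-\vec x|^2}{2(t-s)},\qquad H_T(u):=\frac1T\log W(Tu)+\frac{k|u|}{24}+\para(u).
\]
Up to a deterministic $o(1)$, this equals $T^{-1}\log Z(Tu)+k|u|/24$. We view $H_T$ as a random element of $C(U)$, with the topology of locally uniform convergence.

A \emph{path} is an $H^1$ function on a compact time interval. A \emph{network} is a sequence $\rho=(\rho_1\ge\rho_2\ge\cdots)$ of Borel functions $\RR^2\to[0,\infty)$ that vanish outside the graphs of countably many real paths. We think of $\rho_j(r,z)$ as the reward per unit time of the $j$-th \emph{lane} at time $r$ and location $z$. The \emph{cost} of $\rho$ is
\begin{equation}\label{eq:cost}
\cC(\rho):=\int_\RR\sum_{z\in\RR}\sum_{j\ge1}J(\rho_j(r,z))\,dr,\qquad J(a):=\frac{4\sqrt2}{3}a^{3/2}.
\end{equation}
For a path $\pi:[s,t]\to\Lambda_k$, let $n_\pi(r,z):=\#\{i:\pi_i(r)=z\}$. Each coordinate of $\pi$ occupies its own lane:
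\begin{equation}\label{eq:length}
|\pi|_\rho:=\int_s^t\Big(\sum_z\sum_{j=1}^{n_\pi(r,z)}\rho_j(r,z)-\frac12|\dot\pi(r)|^2\Big)dr,\qquad
e_\rho(u):=\sup\big\{|\pi|_\rho:\pi(s)=\vec x,\ \pi(t)=\vec y\big\}.
\end{equation}

\begin{theorem}\label{thm:main}
As $T\to\infty$, $H_T$ satisfies the Large Deviation Principle (LDP) in $C(U)$ with speed $T$ and good rate function
\[
I(e)=\begin{cases}\cC(\rho)&\text{if $e=e_\rho$ for a network $\rho$ of finite cost},\\ \infty&\text{otherwise}.\end{cases}
\]
\end{theorem}
It is part of the statement that $e_\rho$ is continuous and determines $\cC(\rho)$ when the cost is finite.

The marginal on the KPZ line ensemble has a simple form. Fix $t>0$ and define
\[
f^T_j(x):=\frac1T\log\frac{Z_j(Tt,Tx)}{Z_{j-1}(Tt,Tx)\,\htk(Tt,Tx)}+\frac t{24},\qquad j\ge1,\ x\in\RR.
\]
\begin{theorem}\label{thm:line}
As $T\to\infty$, $f^T$ satisfies the LDP in $C(\mathbb Z_{\ge1}\times\RR)$ with speed $T$ and good rate function
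\[
\cE(f):=\sum_{j\ge1}\int_\RR\Big(\frac12f_j'(x)^2+\frac{f_j(x)}t\Big)dx
\]
if $f_1\ge f_2\ge\dots\ge0$ and every $f_j$ is locally $H^1$, and $\cE(f):=\infty$ otherwise.
\end{theorem}

We turn to the Lyapunov exponents.
\begin{cor}\label{cor:general}
For any $u_i\in U_{k_i}$ and $m_i\in\RR$, $i=1,\dots,n$,
\[
\lim_{T\to\infty}\frac1T\log\EE\Big[\prod_{i=1}^nZ(Tu_i)^{m_i}\Big]=\sup_{\cC(\rho)<\infty}\Big\{\sum_{i=1}^nm_i\Big(e_\rho(u_i)-\frac{k_i|u_i|}{24}\Big)-\cC(\rho)\Big\}.
\]
\end{cor}
At a fixed time the exponents are explicit. For $x_1<\dots<x_n$ and $\vec m\in[0,\infty)^n$, put
\begin{equation}\label{eq:gamma}
\gamma(t,\vec x,\vec m):=\inf\Big\{\sum_{i=1}^n\Big(\frac{m_it}2\Big(b_i+\frac{x_i}t\Big)^2+\frac{(m_i^3-m_i)t}{24}-\frac{m_ix_i^2}{2t}\Big):b_i-b_{i+1}\ge\frac{m_i+m_{i+1}}2\Big\}.
\end{equation}
Lin \cite[Theorem 1.1]{Lin23} proved that $T^{-1}\log\EE[\prod_iZ_1(Tt,Tx_i)^{m_i}]\to\gamma(t,\vec x,\vec m)$ for positive integers $m_i$.
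\begin{cor}\label{cor:explicit}
(a) For real $m_{i,k}\ge0$, set $m^{(j)}_i:=\sum_{k=j}^Km_{i,k}$. Then
\[
\lim_{T\to\infty}\frac1T\log\EE\Big[\prod_{i=1}^n\prod_{k=1}^KZ_k(Tt,Tx_i)^{m_{i,k}}\Big]=\sum_{j=1}^K\gamma(t,\vec x,\vec m^{(j)}).
\]
(b) For $p_1,\dots,p_k\in\RR$, let $\hat p_1\ge\dots\ge\hat p_k$ be the increments of the least concave majorant of $j\mapsto p_1+\dots+p_j$ on $\{0,\dots,k\}$. Then
\[
\lim_{T\to\infty}\frac1T\log\EE\Big[\prod_{j=1}^k\Big(\frac{Z_j(Tt,0)}{Z_{j-1}(Tt,0)}\Big)^{p_j}\Big]=\frac t{24}\sum_{j=1}^k\big((\hat p_j)_+^3-p_j\big).
\]
\end{cor}
In particular, $Z_k(Tt,0)^m$ has exponent $kt(m^3-m)/24$ for every real $m\ge0$. Theorem \ref{thm:main} also gives limit shapes under conditioning, such as the following.
\begin{cor}\label{cor:shape}
For $a>0$, we have $T^{-1}\log\PP(f_k^T(0)\ge at)\to-ktJ(a)$. Conditioned on this event, $H_T\to e_\rho$ in probability, where $\rho_1=\dots=\rho_k=a\mathbf 1_{[0,t]\times\{0\}}$ and $\rho_{k+1}=0$.
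\end{cor}
\begin{rmk}
If $E_1>E_2>\cdots$ are the positive eigenvalues of $\frac12\partial_{xx}+V$, the sharp Lieb--Thirring inequality with exponent $3/2$ reads $\sum_jJ(E_j)\le\frac12\int V^2$, with equality for multi-solitons. The sum over $j$ in \eqref{eq:cost} can be seen as a counterpart of this inequality for noise of order one. We do not use the analogy.
\end{rmk}

\subsection{Proof idea}
We show that $H_T$ is exponentially tight, so it satisfies an LDP along subsequences. The task is to identify each subsequential rate function $I_*$ with $I$.

\subsubsection{Upper bound}
The main issue is to exclude a discount for several paths that use the same macroscopic location. We settle it by proving Theorem \ref{thm:line} first. The Gibbs property prices the top $K$ curves only relative to the next curve, which might be raised as well. A convexity of $p\mapsto p^{-1}\log\EE[W^p]$ shows that, at finite rate, the $K$-th curve is raised by only $O(K^{-1/2})$. We can then lower all the raised curves together by a Cameron--Martin shift and read off the cost. After that, we construct a network from $e$ by differentiating $e$ along its geodesics.

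\subsubsection{Lower bound}
Given a network $\sigma$, we move its lanes slightly apart, so that they can be created independently. This yields $e\ge e_\sigma$ with $I_*(e)\le\cC(\sigma)$. By the upper bound, $e$ comes from a network that weakly majorizes $\sigma$ at each point and costs no more. The strict convexity of $J$ forces $e=e_\sigma$.

\subsection{Discussion}
Our starting point is \cite{Lin23}, whose limit theorem is Corollary \ref{cor:explicit}(a) for $K=1$ and integer powers. We use that theorem only to put a variational formula in the form \eqref{eq:gamma}. Our comparison of nearby endpoints through a thin time layer adapts \cite[Section 4]{Lin23}.

Das, Dauvergne and Vir\'ag \cite{DDV24} proved the metric-level LDP for the directed landscape, which describes one path at zero temperature. Planted networks, the $3/2$-power cost, and the use of strict monotonicity in the lower bound come from their work. On $U_1$ our rate function is theirs, up to normalization. The higher layers carry information that is absent there: the restriction of $e_\rho$ to $U_1$ depends only on $\rho_1$, and in \eqref{eq:KM} the other lanes are hidden by exponentially precise cancellations.

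Ganguly and Hegde \cite{GH22} used the Gibbs property to obtain sharp one- and two-point upper tails for the top curve of the KPZ line ensemble. They control the second curve by a van den Berg--Kesten type inequality proved in \cite{GHZ25}, where it is also shown that such inequalities can fail for general polymers. We need no inequality of this type. Finally, De Luca and Le Doussal \cite{DL16} computed the one-point right tail of $\log Z_k$ by the non-rigorous replica method.

\subsection{Literature Review}
One-point Lyapunov exponents and upper tails of the SHE were obtained in \cite{CG20,DT21,GL23}. Multi-point exponents and limit shapes in the high-moment regime appear in \cite{Tsa23,LT23}. At zero temperature, see \cite{QT21} for TASEP, \cite{DT24} for the parabolic Airy process, and \cite{Dau23} for an LDP for the recentered Airy line ensemble on a compact set. Lower tails occur at speed $T^2$ \cite{Tsa22} and have infinite rate in our theorems.

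\subsection*{Outline}
Section \ref{sec:sub} collects properties of subsequential rate functions, and Section \ref{sec:line} proves Theorem \ref{thm:line}. Sections \ref{sec:up} and \ref{sec:low} contain the upper and lower bounds. Section \ref{sec:cont} establishes exponential tightness, and Section \ref{sec:final} proves Theorem \ref{thm:main} and the corollaries. Two auxiliary estimates are proved in the appendices.

\section{Subsequential rate functions}\label{sec:sub}
For $e\in C(U)$, write $\bar e:=e-\para$. A \emph{segment} is an element $\ell=(s,x;t,y)$ of $U_1$, identified with the straight line between its endpoints. Its \emph{$D$-tube} consists of the points $(r,z)$ with $s<r<t$ whose spatial distance from that line is less than $D$. Let $\ell^j\in U_j$ consist of $j$ copies of $\ell$, and set
\[
b_j(e;\ell):=\bar e(\ell^j)-\bar e(\ell^{j-1}),\qquad \bar e(\ell^0):=0.
\]
Thus $f_j^T(x)=b_j(H_T;(0,0;t,x))$. By translation and shear invariance of the noise, the law of $(b_j(H_T;\ell))_j$ depends on $\ell$ only through $|\ell|$. The \emph{chords} of $u\in U_k$ are the segments $(s,x_i;t,y_i)$.

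We use the one-point tails of the KPZ equation, from \cite{DT21} and \cite{Tsa22} respectively: for $a>0$,
\begin{equation}\label{eq:onept}
\lim_{T\to\infty}\frac1T\log\PP\big(\bar H_T(\ell)\ge a|\ell|\big)=-|\ell|J(a),\qquad
\lim_{T\to\infty}\frac1T\log\PP\big(\bar H_T(\ell)\le-a\big)=-\infty.
\end{equation}
The next three results are proved in Appendix \ref{app:mom}, Appendix \ref{app:loc} and Section \ref{sec:cont}.

\begin{lem}\label{lem:mom}
For $k\ge1$ and $p\in\RR$, there is $C=C(k,p)$ such that $\EE[W(u)^p]\le e^{C(1+|u|)}$ for all $u\in U_k$. Moreover,
\begin{equation}\label{eq:convex}
\log\EE[W(u)^p]\le p(1-p)\,\EE[\log W(u)],\qquad p\in(0,1).
\end{equation}
\end{lem}

\begin{lem}\label{lem:loc}
For each $k$ there is $C_k$ with the following property. Fix $M,D,\delta>0$, and call a duration $\tau$ admissible if $D^2\ge2\tau(C_k\tau+M+1)$.

(a) Let $u\in U_k$ have admissible duration. Split its chords into consecutive blocks $u_1,\dots,u_n$, and assume that chords in different blocks have disjoint $D$-tubes. Then $\PP(|\bar H_T(u)-\sum_i\bar H_T(u_i)|>\delta)\le e^{-MT}$ for large $T$.

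(b) Let $\ell_1,\dots,\ell_n$ be segments with admissible durations and disjoint $D$-tubes, and put $Y_i:=(\bar H_T(\ell_i^j))_{j\le k}$. For large $T$, there are independent vectors $Y_1',\dots,Y_n'$ with $\PP(\max_i|Y_i-Y_i'|>\delta)\le e^{-MT}$.
\end{lem}

\begin{prop}\label{prop:cont}
Every sequence $T\to\infty$ has a subsequence along which $H_T$ satisfies the LDP in $C(U)$ with speed $T$ and a good rate function $I_*$. If $I_*(e)<\infty$, then for $s<r<t$,
\begin{equation}\label{eq:comp}
e(s,\vec x;t,\vec y)=\max_{\vec z\in\Lambda_k}\big\{e(s,\vec x;r,\vec z)+e(r,\vec z;t,\vec y)\big\}.
\end{equation}
\end{prop}

Until the end of Section \ref{sec:low}, we fix such a subsequence and take limits along it. We call $e$ \emph{attainable} if $I_*(e)<\infty$. Probability estimates become constraints on $e$ through
\begin{equation}\label{eq:transfer}
\liminf_{T\to\infty}\frac1T\log\PP(H_T\in O)\ge-I_*(e)\qquad\text{for every open }O\ni e.
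\end{equation}

\begin{lem}\label{lem:basic}
Let $e$ be attainable.

(a) If $u\in U_k$ splits as in Lemma \ref{lem:loc}(a) and $|u|$ is small depending on $e,k,D$, then $\bar e(u)=\sum_i\bar e(u_i)$.

(b) For $u\in U_k$, we have $0\le\bar e(u)\le\sum_{i=1}^k\bar e(s,x_i;t,y_i)$.

(c) For every segment, $b_1(e;\ell)\ge b_2(e;\ell)\ge\dots\ge0$.

(d) There is a nondecreasing $G:\RR\to[0,I_*(e)]$ such that $\bar e(u)\le k|u|^{1/3}(G(t)-G(s))^{2/3}$ for $u\in U_k$.
\end{lem}
\begin{proof}
Part (a) follows from \eqref{eq:transfer} and Lemma \ref{lem:loc}(a) with $M>I_*(e)$.

By \eqref{eq:onept}, $\bar e\ge0$ on $U_1$. Suppose that $u\in U_k$ has disjoint chords, and cut them at finely spaced times. By \eqref{eq:comp}, $\bar e(u)$ is at least the sum of $\bar e$ over the pieces, and each term is nonnegative by (a). By continuity, $\bar e\ge0$ on $U$.

Write $u_{[a,b]}$ for the configuration of chords $a,\dots,b$. If the chords are disjoint, all minors of the matrix in \eqref{eq:KM} are positive. Apply the Desnanot--Jacobi identity at $Tu$ and drop the product of the two off-diagonal minors. The determinants of heat kernels are asymptotic to their diagonal products, so for $k\ge2$,
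\begin{equation}\label{eq:DJ}
\bar e(u_{[1,k]})-\bar e(u_{[1,k-1]})\le\bar e(u_{[2,k]})-\bar e(u_{[2,k-1]}).
\end{equation}
By continuity this holds for all $u$. Iterating, we bound the left side by $\bar e(u_{[k,k]})$, which completes (b). Taking $u=\ell^k$ in \eqref{eq:DJ} shows that $b_j(e;\ell)$ is nonincreasing in $j$. All partial sums of this sequence are nonnegative, so (c) follows.

For segments $\ell_i$ with non-overlapping time intervals, the $\bar H_T(\ell_i)$ are independent. Hence \eqref{eq:onept} and \eqref{eq:transfer} give $\sum_i|\ell_i|J(\bar e(\ell_i)/|\ell_i|)\le I_*(e)$. Let $G(t)$ be the supremum of these sums over finite families with times in $(-\infty,t]$. For a segment over $[s,t]$, we have $|\ell|J(\bar e(\ell)/|\ell|)\le G(t)-G(s)$. Now (d) follows from $J(a)\ge a^{3/2}$ and (b).
\end{proof}

\section{The KPZ line ensemble}\label{sec:line}
By the contraction principle, $f^T$ satisfies the LDP along our subsequence with the good rate function
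\[
\cE_*(f):=\min\{I_*(e):b_j(e;(0,0;t,x))=f_j(x)\text{ for all }j,x\}.
\]
We will show $\cE_*=\cE$. This proves Theorem \ref{thm:line}, because the original sequence was arbitrary.

By \cite[Theorem 2.15]{CH16} and \cite[Corollary 1.9]{Nic21}, the curves $\log(Z_j/Z_{j-1})(t,\cdot)+\log(t^{1-j}(j-1)!)$ have the Brownian Gibbs property with Hamiltonian $e^x$; see \cite{DS26} for this normalization. After scaling, this means the following. Condition on $f^T$ outside $\{1,\dots,K\}\times(a,b)$. Then the curves $f^T_j(x)-x^2/2t$, $j\le K$, have the law of independent Brownian bridges on $[a,b]$ with diffusivity $1/T$, reweighted by
\[
\mathsf w(f^T):=\exp\Big(-\sum_{j=1}^K\frac jt\int_a^be^{T(f^T_{j+1}-f^T_j)}dx\Big).
\]

\begin{lem}\label{lem:shift}
Let $\psi_1,\dots,\psi_K\in C_c^\infty(\RR)$ and $\psi_j=0$ for $j>K$. Assume that, for each $j$, we have $f_j-f_{j+1}>\psi_j-\psi_{j+1}$ on the closure of $\{\psi_j>\psi_{j+1}\}$. Then
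\[
\cE_*(f)\ge\cE_*(f-\psi)+L_\psi(f),\qquad L_\psi(f):=\sum_{j=1}^K\int\Big(-f_j\psi_j''+\frac{\psi_j}t-\frac12(\psi_j')^2\Big)dx.
\]
\end{lem}
\begin{proof}
Let $(a,b)$ contain the supports. The Gibbs property and the Cameron--Martin formula give
\[
\PP(f^T+\psi\in O)=\EE\Big[\mathbf 1_O(f^T)\,e^{TL_\psi(f^T)}\frac{\mathsf w(f^T-\psi)}{\mathsf w(f^T)}\Big].
\]
Take $O$ to be a small neighborhood of $f$. Where $\psi_j\le\psi_{j+1}$, subtracting $\psi$ does not increase the $j$-th integrand in $\mathsf w$. Elsewhere, the new integrand is at most $1$ when $f^T\in O$, by assumption. So the ratio of weights is bounded below uniformly in $T$. Let $T\to\infty$, and then shrink $O$ to $f$.
\end{proof}

\begin{lem}\label{lem:decay}
If $\cE_*(f)<\infty$, then $\sup_xf_K(x)\to0$ as $K\to\infty$, and $f_1(x)\to0$ as $|x|\to\infty$.
\end{lem}
\begin{proof}
Let $e$ be an attainable element that gives $f$, and let $\ell=(0,0;t,x)$. Any zero $e'$ of $I_*$ has $b_1(e';\ell)=0$ by \eqref{eq:onept}, hence $\bar e'(\ell^K)=0$ by Lemma \ref{lem:basic}(c). Therefore $\bar H_T(\ell^K)\to0$ in probability, and also in $L^1$ by Lemma \ref{lem:mom}. This gives $\EE\log W(T\ell^K)=-TKt/24+o(T)$. By \eqref{eq:convex}, for $p\in(0,1)$,
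\[
\limsup_{T\to\infty}\frac1T\log\EE\big[e^{pT\bar H_T(\ell^K)}\big]\le\frac{pKt}{24}-\frac{p(1-p)Kt}{24}=\frac{p^2Kt}{24}.
\]
Markov's inequality and \eqref{eq:transfer} yield $p\,\bar e(\ell^K)\le I_*(e)+p^2Kt/24$. Since $Kf_K(x)\le\bar e(\ell^K)$, the choice $p=K^{-1/2}$ gives $f_K(x)\le K^{-1/2}(I_*(e)+t/24)$ for $K\ge2$.

Next, suppose that $f_1\ge2\e>0$ on an unbounded set. By Lemma \ref{lem:basic}(d), there is $\eta\in(0,t)$ such that $\bar e\le\e$ on segments of duration $\eta$. By \eqref{eq:comp}, for each $x$ there is $z$ with
\[
f_1(x)+\frac{t\,(z-\eta x/t)^2}{2\eta(t-\eta)}=\bar e(0,0;\eta,z)+\bar e(\eta,z;t,x).
\]
The right side is bounded, so $z-\eta x/t$ is bounded. Thus, for any $n$ and $D$, there are $n$ segments over $[\eta,t]$ with disjoint $D$-tubes on which $\bar e\ge\e$. Apply Lemma \ref{lem:loc}(b) with $M>I_*(e)$ and $D$ large. Together with \eqref{eq:onept} and \eqref{eq:transfer}, it gives $I_*(e)\ge n(t-\eta)J(\e/(t-\eta))$. This is false for large $n$.
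\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
We first show $\cE_*\le\cE$. The good rate function $I_*$ has a zero, so $\cE_*(0)=0$ by the beginning of the previous proof. Suppose that $f$ is ordered and has finitely many nonzero curves, all in $C_c^\infty$. Lemma \ref{lem:shift}, applied at $0$ with $\psi=-f$, gives $\cE_*(f)\le\cE(f)$. For general $f$ with $\cE(f)<\infty$, we discard the curves of large index, multiply by a smooth cutoff, and mollify. These operations preserve the order and approximate both $f$ and $\cE(f)$. Lower semicontinuity of $\cE_*$ gives the inequality.

For the converse, let $\cE_*(f)<\infty$. By Lemma \ref{lem:basic}(c), $f$ is ordered and nonnegative. Put $S_j:=f_1+\dots+f_j$. For nonnegative $\chi\in C_c^\infty$, Lemma \ref{lem:shift} with $K=j$ and $\psi_1=\dots=\psi_j=-\chi$ gives
\[
\int S_j\chi''\le\cE_*(f)+j\int\Big(\frac\chi t+\frac12(\chi')^2\Big).
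\]
All $\chi\in C_c^\infty(a,b)$ with $\|\chi'\|_2\le1$ become nonnegative after adding one fixed test function. So $\int S_j\chi''$ is bounded over this class, which means that $S_j''\in H^{-1}(a,b)$. Hence every $f_j$ is locally $H^1$.

Fix $\e>0$ and put $g_j:=(f_j-\e)_+$. By Lemma \ref{lem:decay}, these functions have compact support and vanish for $j$ larger than some $K$. Also, $0\le g_j-g_{j+1}\le f_j-f_{j+1}$. For $\theta>0$, let $\chi_j$ be the mollification of $(g_j-g_{j+1}-\theta)_+$ at scale $\eta$, and set $\psi_j:=\chi_j+\dots+\chi_K$. When $\eta$ is small, uniform continuity gives $\chi_j<f_j-f_{j+1}$ on the support of $\chi_j$. So Lemma \ref{lem:shift} gives $\cE_*(f)\ge L_\psi(f)$. As $\eta\to0$ and then $\theta\to0$, we have $\psi_j\to g_j$ in $H^1$. Therefore
\[
\cE_*(f)\ge\sum_j\int\Big(f_j'g_j'+\frac{g_j}t-\frac12(g_j')^2\Big)=\sum_j\int_{\{f_j>\e\}}\Big(\frac12(f_j')^2+\frac{f_j-\e}t\Big).
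\]
Letting $\e\to0$ gives $\cE_*(f)\ge\cE(f)$.
\end{proof}

We record the one-point marginal. Since $\frac12(f_j')^2+f_j/t\ge\sqrt{2f_j/t}\,|f_j'|$, a curve with $f_j(0)=a_j$ contributes at least $tJ(a_j/t)$ to $\cE$. Equality holds for $f_j(x)=(\sqrt{a_j}-|x|/\sqrt{2t})_+^2$, and these curves are ordered when the $a_j$ are. Thus $(b_j(H_T;\ell))_{j\le k}$ satisfies the LDP with rate function
\begin{equation}\label{eq:layers}
\sum_{j=1}^k|\ell|\,J(a_j/|\ell|)\ \text{ if }a_1\ge\dots\ge a_k\ge0,\qquad\infty\ \text{ otherwise}.
\end{equation}
Let $e$ be attainable, and let $\ell_1,\dots,\ell_n$ have disjoint $D$-tubes and durations that are small depending only on $e,k,D$. Combining \eqref{eq:layers} with Lemma \ref{lem:loc}(b) and \eqref{eq:transfer}, we get
\begin{equation}\label{eq:packing}
\sum_{i=1}^n\sum_{j=1}^k|\ell_i|\,J\big(b_j(e;\ell_i)/|\ell_i|\big)\le I_*(e).
\end{equation}

\section{The upper bound}\label{sec:up}
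Let $Q_n(r)$ be the dyadic interval of length $2^{-n}$ that contains $r$. For a path $\pi$, extended by constants outside its domain, and an interval $Q=[s,t]$, write $\pi[Q]:=(s,\pi(s);t,\pi(t))$.

\begin{prop}\label{prop:up}
Let $e$ be attainable. There is a network $\rho$ with $e=e_\rho$ and $\cC(\rho)\le I_*(e)$. Given any countable family of real paths, we can choose $\rho$ so that, for each $\zeta$ in the family and a.e.\ $r$ in its domain,
\begin{equation}\label{eq:density}
\rho_j(r,\zeta(r))=\lim_{n\to\infty}2^nb_j\big(e;\zeta[Q_n(r)]\big),\qquad j\ge1.
\end{equation}
\end{prop}

\subsection{Densities along paths}
\begin{lem}\label{lem:density}
Let $e$ be attainable, and let $\pi,\pi'$ be $\Lambda_k$-valued paths.

(a) The limit $\lambda^\pi(r):=\lim_n2^n\bar e(\pi[Q_n(r)])$ exists a.e.\ and locally in $L^1$. For every interval $Q$,
\begin{equation}\label{eq:len}
e(\pi[Q])\ge\int_Q\big(\lambda^\pi-\tfrac12|\dot\pi|^2\big)dr.
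\end{equation}

(b) If $u$ has dyadic times $s,t$, there is a path with $\pi[[s,t]]=u$ and equality in \eqref{eq:len} for $Q=[s,t]$. We call it a geodesic.

(c) We have $\lambda^\pi=\lambda^{\pi'}$ a.e.\ on $\{\pi=\pi'\}$.

(d) For a.e.\ $r$, we have $\lambda^\pi(r)=\sum_c\lambda^{\pi_c}(r)$. Here $c$ runs over the maximal blocks of coordinates that agree at time $r$, and $\pi_c:=(\pi_i)_{i\in c}$.
\end{lem}
\begin{proof}
(a) By \eqref{eq:comp}, $r\mapsto2^ne(\pi[Q_n(r)])$ is a dyadic supermartingale on each unit interval. It is the sum of $2^n\para(\pi[Q_n(r)])$, which converges to $-\frac12|\dot\pi|^2$ a.e.\ and in $L^1$, and of $2^n\bar e(\pi[Q_n(r)])$, which is bounded in $L^{3/2}$ by Lemma \ref{lem:basic}(d). So it is uniformly integrable. This gives the convergence, and \eqref{eq:len} for dyadic endpoints. Other endpoints follow by continuity.

(b) Use \eqref{eq:comp} repeatedly to choose $\pi$ at dyadic times so that $\sum_Qe(\pi[Q])=e(u)$ for all large $n$. The sum is over the dyadic intervals of length $2^{-n}$ in $[s,t]$. By Lemma \ref{lem:basic}(d) and H\"older's inequality, $\sum_Q\bar e(\pi[Q])$ is bounded in $n$. So the discrete energies $-\sum_Q\para(\pi[Q])$ are bounded, and $\pi$ extends to an $H^1$ path. Let $n\to\infty$ and use (a).

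(c) At a.e.\ $r\in\{\pi=\pi'\}$, the two paths have a common derivative $v$, and $r$ is a Lebesgue point of the integrand in \eqref{eq:len}. Fix $\theta\in(0,\frac12)$. Travel between the endpoints of $\pi'[Q_n(r)]$ by following $\pi$, except on the first and last fraction $\theta$ of the interval, where we use straight lines. These lines have velocity $v+o(1)$. By \eqref{eq:comp}, $\bar e\ge0$ and \eqref{eq:len},
\[
2^ne(\pi'[Q_n(r)])\ge(1-2\theta)\lambda^\pi(r)-\tfrac12|v|^2+o(1).
\]
Let $n\to\infty$ and $\theta\to0$ to get $\lambda^{\pi'}(r)\ge\lambda^\pi(r)$. Then exchange the two paths.

(d) Different blocks stay a positive distance apart near $r$, so Lemma \ref{lem:basic}(a) applies for large $n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:up}}
Enlarge the given family by the coordinates of one geodesic for each $u\in U$ with dyadic coordinates, and enumerate it as $\zeta_1,\zeta_2,\dots$. By Lemma \ref{lem:density}(a) and (c), outside a null set of times, the limits in \eqref{eq:density} exist and agree wherever two of these paths meet. We use \eqref{eq:density} to define $\rho$ on their graphs at such times, and put $\rho=0$ elsewhere. This is a network by Lemma \ref{lem:basic}(c).

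Let $\pi$ be any $\Lambda_k$-valued path. By Lemma \ref{lem:density}(c), for a.e.\ $r$, a block $c$ located at $z=\zeta_i(r)$ has $\lambda^{\pi_c}(r)=\sum_{j\le|c|}\rho_j(r,z)$. Every other block has $\lambda^{\pi_c}(r)\ge0$. By Lemma \ref{lem:density}(d),
\[
\lambda^\pi(r)\ge\sum_z\sum_{j=1}^{n_\pi(r,z)}\rho_j(r,z)\qquad\text{for a.e. }r,
\]
with equality for the chosen geodesics. Hence $e\ge e_\rho$, with equality at dyadic $u$. For general $u$, take dyadic $u'\to u$ with $s<s'<t'<t$, $|\vec x'-\vec x|\le s'-s$ and $|\vec y-\vec y'|\le t-t'$. Adding straight pieces gives $e_\rho(u)\ge e_\rho(u')-o(1)=e(u')-o(1)$. Thus $e=e_\rho$.

It remains to bound the cost. Fix $N,k,D$. For each dyadic interval $Q$ of length $2^{-n}$, consider the sets $S\subset\{1,\dots,N\}$ such that the paths $\zeta_i$, $i\in S$, are defined on $Q$ and the segments $\zeta_i[Q]$ have disjoint $D$-tubes. On $Q$, define
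\[
\Theta_n:=\max_S\sum_{i\in S}\sum_{j=1}^kJ\big(2^nb_j(e;\zeta_i[Q])\big).
\]
By \eqref{eq:packing}, $\int\Theta_n\le I_*(e)$ for large $n$. Let $P(r)$ be the set of values $\zeta_i(r)$ of those paths with $i\le N$ that are defined at $r$. For a.e.\ $r$ at which the points of $P(r)$ are more than $2D$ apart, choosing one path through each point gives
\[
\liminf_{n\to\infty}\Theta_n(r)\ge\sum_{z\in P(r)}\sum_{j=1}^kJ(\rho_j(r,z)).
\]
Apply Fatou's lemma, let $D\to0$, and let $N,k\to\infty$. We obtain $\cC(\rho)\le I_*(e)$. \qed

\section{The lower bound}\label{sec:low}
\begin{prop}\label{prop:low}
If $\cC(\sigma)<\infty$, then $e_\sigma\in C(U)$ and $I_*(e_\sigma)=\cC(\sigma)$.
\end{prop}

\subsection{Simple networks}
Call $\sigma$ \emph{simple} if $\sigma_2=0$, and $\sigma_1$ is constant on each of finitely many disjoint closed segments and vanishes elsewhere.

\begin{lem}\label{lem:simple}
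For simple $\sigma$, there is $e\ge e_\sigma$ with $I_*(e)\le\cC(\sigma)$.
\end{lem}
\begin{proof}
Consider the pieces $\ell$ of the segments of $\sigma$ that span a full dyadic interval of length $2^{-n}$, and let $a_\ell$ be the value of $\sigma_1$ on $\ell$. Let $F_n$ be the closed set of $e$ with $\bar e(\ell)\ge a_\ell|\ell|$ for all these pieces. The pieces have disjoint $D$-tubes for some $D$ that does not depend on $n$. For large $n$, Lemma \ref{lem:loc}(b) with $M>\cC(\sigma)$ and \eqref{eq:onept} give
\[
\liminf_{T\to\infty}\frac1T\log\PP(H_T\in F_n)\ge-\cC(\sigma).
\]
So the compact sets $F_n\cap\{I_*\le\cC(\sigma)\}$ are nonempty. They decrease in $n$ by \eqref{eq:comp}, and we take $e$ in their intersection. Apply Proposition \ref{prop:up} with the segments of $\sigma$ as the given family. Then $\rho_1\ge\sigma_1$ at a.e.\ time, so $e=e_\rho\ge e_\sigma$.
\end{proof}

\begin{lem}\label{lem:approx}
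Let $\cC(\sigma)<\infty$, $u_1,\dots,u_n\in U$ and $\e>0$. There is a simple $\sigma'$ with $\cC(\sigma')\le\cC(\sigma)+\e$ and $e_{\sigma'}(u_i)\ge e_\sigma(u_i)-\e$ for all $i$.
\end{lem}
\begin{proof}
By H\"older's inequality, $e_\sigma$ is finite. Fix $\delta>0$, and choose a path $\pi^i$ for $u_i$ with $|\pi^i|_\sigma\ge e_\sigma(u_i)-\delta$. Let $L_i$ be the integrand of $|\pi^i|_\sigma$ in \eqref{eq:length}, and let $k$ be the largest number of coordinates among these paths. Let $P(r)$ be the set of locations that they occupy at time $r$, and put $c(r):=\sum_{z\in P(r)}\sum_{j\le k}J(\sigma_j(r,z))$. Note that $\int c\le\cC(\sigma)$.

Almost every $r$ has the following properties. It is not an endpoint of a domain, it is a Lebesgue point of $c$ and of the $L_i$, and all coordinates located at $z\in P(r)$ have a common derivative $v(z)$. Fix such an $r$ and small $\theta,\tau>0$. For $z\in P(r)$ and $j\le k$, assign the value $\sigma_j(r,z)$ to the segment
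\[
r'\mapsto z+v(z)(r'-r)+j\theta\tau,\qquad r'\in[r+\theta\tau,\,r+(1-\theta)\tau].
\]
For small $\tau$, these segments are disjoint. Their total cost is at most $\tau c(r)$.

Reroute each $\pi^i$ that is defined at $r$ as follows. Its $j$-th coordinate at $z$ moves straight to the start of the segment indexed by $(z,j)$, follows it, and moves straight to its original location at time $r+\tau$. For small $\tau$, the coordinates stay ordered, and the connecting pieces have speed at most $|v(z)|+k+1$. So the new length over $[r,r+\tau]$ is at least $\tau(L_i(r)-C(r)\theta)$. Choose $\theta=\theta(r)$ with $C(r)\theta\le\delta$. For all small $\tau$, the new length is then at least $\int_r^{r+\tau}(L_i-2\delta)$, and the cost is at most $\int_r^{r+\tau}(c+\delta)$.

By Vitali's covering theorem, finitely many disjoint intervals of this kind cover the domains, up to a set on which each $\pi^i$ collects reward at most $\delta$. We perform the construction on these intervals and leave the paths unchanged elsewhere. The errors in cost and in length are $O(\delta)$, so it suffices to take $\delta$ small.
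\end{proof}

\subsection{Proof of Proposition \ref{prop:low}}
For finite $F\subset U$ and $\e>0$, the set
\[
\{e:I_*(e)\le\cC(\sigma)+\e,\ e\ge e_\sigma-\e\text{ on }F\}
\]
is compact, and it is nonempty by Lemmas \ref{lem:simple} and \ref{lem:approx}. These sets have the finite intersection property. So there is $e\ge e_\sigma$ with $I_*(e)\le\cC(\sigma)$.

Apply Proposition \ref{prop:up} to $e$, with the paths that support $\sigma$ as the given family. We obtain $e=e_\rho$ and
\begin{equation}\label{eq:chain}
\cC(\rho)\le I_*(e)\le\cC(\sigma).
\end{equation}
Let $\zeta$ be one of these paths and $Q$ an interval in its domain. Sending $k$ coordinates along $\zeta$ gives
\[
e(\zeta[Q]^k)\ge\int_Q\Big(\sum_{j\le k}\sigma_j(r,\zeta(r))-\frac k2\dot\zeta(r)^2\Big)dr.
\]
By Lebesgue differentiation and \eqref{eq:density}, for a.e.\ $r$ and all $z,k$, we have $\sum_{j\le k}\rho_j(r,z)\ge\sum_{j\le k}\sigma_j(r,z)$. The sequence $J'(\sigma_j)$ is nonnegative and nonincreasing, so summation by parts gives $\sum_{j\le k}J'(\sigma_j)(\rho_j-\sigma_j)\ge0$. Hence
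\[
\cC(\rho)\ge\cC(\sigma)+\int\sum_z\sum_j\big(J(\rho_j)-J(\sigma_j)-J'(\sigma_j)(\rho_j-\sigma_j)\big)\,dr.
\]
Each summand is nonnegative and vanishes only if $\rho_j=\sigma_j$. By \eqref{eq:chain}, $\rho(r,\cdot)=\sigma(r,\cdot)$ for a.e.\ $r$. Thus $e=e_\sigma$, and equality holds in \eqref{eq:chain}. \qed

\section{A continuity result for the partition functions}\label{sec:cont}
In this section we prove Proposition \ref{prop:cont}, using only the appendices. Fix $k$ and put $N(u):=2+|u|+|\vec x|+|\vec y|$. As coordinates on $U_k$, take $s,|u|,x_1,y_1$ and the gaps of $\vec x$ and $\vec y$. In these coordinates, $\{|u|\ge1\}$ is a union of unit lattice cubes.

\begin{lem}\label{lem:sup}
The field $W$ has a continuous positive version. For all large $p$, there is $C=C(k,p)$ such that for each of the above cubes $\mathcal Q$ and each $u\in\mathcal Q$,
\[
\EE\Big[\sup_{\mathcal Q}(W^p+W^{-p})\Big]\le N(u)^pe^{C|u|}.
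\]
\end{lem}
\begin{proof}
Let $u,u'\in\mathcal Q$ be at distance $\delta$. We claim that for $p\ge2$,
\begin{equation}\label{eq:holder}
\|W(u)-W(u')\|_p\le N(u)e^{C|u|}\delta^{1/32}.
\end{equation}
By Lemma \ref{lem:mom}, we may assume that $\delta$ is small. Put $\eta:=\delta^{1/4}$, $s_1:=s+\eta$ and $t_1:=t-\eta$. Let $\nu_u,\nu_{u'}$ be the densities of $(X(s_1),X(t_1))$ under $\bP_u,\bP_{u'}$. By \eqref{eq:HC}, for $\tau\in[\eta/2,2\eta]$, the gradient of $\log\sg(\tau,\vec x,\vec z)$ in $(\tau,\vec x)$ is at most $C\eta^{-2}(1+|\vec x|+|\vec z|)^2$. By \eqref{eq:tube}, the bridges have second moments at most $CN(u)^2$. Differentiating the normalized density \eqref{eq:fdd} along the line from $u$ to $u'$, we get $\|\nu_u-\nu_{u'}\|_1\le CN(u)^2\delta\eta^{-2}$.

Extend the kernels by zero outside their time simplices. By \eqref{eq:F},
\[
\|\sr_n^u-\sr_n^{u'}\|_2^2\le\int\big(F_n^u(\vec r)+F_n^{u'}(\vec r)\big)\,\|\sr_n^u(\vec r,\cdot)-\sr_n^{u'}(\vec r,\cdot)\|_1\,d\vec r.
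\]
If $s_1<r_1$ and $r_n<t_1$, the Markov property bounds the $L^1$ norm by $k^n\|\nu_u-\nu_{u'}\|_1$. Otherwise we bound it by $2k^n$. In that case the first or the last time gap $g$ in \eqref{eq:F} is at most $2\eta$, so we may insert the factor $(2\eta/g)^{1/4}$. Evaluating the Dirichlet integrals gives
\[
\|\sr_n^u-\sr_n^{u'}\|_2^2\le\big(N(u)^2\delta\eta^{-2}+\eta^{1/4}\big)\frac{C^n|u|^{n/2}}{\Gamma(n/2+1/4)}.
\]
Now \eqref{eq:holder} follows from \eqref{eq:hyper}.

By H\"older's inequality and the negative moments in Lemma \ref{lem:mom}, \eqref{eq:holder} also holds for $1/W$. Kolmogorov's criterion gives continuous versions of $W$ and $1/W$, and the stated bound. The same argument, with other constants, gives continuity on $\{|u|\ge c\}$ for every $c>0$.
\end{proof}

Let $\sg$ and $\Delta$ be as in \eqref{eq:HC}, and define
\[
\tilde H_T(u):=\frac1T\log\big(W(Tu)\,\sg(T|u|,T\vec x,T\vec y)\big)+\frac{k|u|}{24}.
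\]
By the Hoffman--Wielandt inequality, the integrand in \eqref{eq:HC} is largest at the identity matrix, where it equals $e^{-|\vec x-\vec y|^2/2\tau}$. Its logarithm is Lipschitz in $V$ with constant $2|\vec x||\vec y|/\tau$. So the integral lies between its maximum and $c(1+|\vec x||\vec y|/\tau)^{-k^2}$ times its maximum. Thus, for $|u|$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{eq:tilde}
|\tilde H_T(u)-H_T(u)|\le CT^{-1}\log(2+T+|\vec x|+|\vec y|).
\end{equation}
The Markov property of the bridges and \eqref{eq:chaos} give the semigroup identity: almost surely,
\begin{equation}\label{eq:semigroup}
e^{T\tilde H_T(s,\vec x;t,\vec y)}=T^{k^2}\int_{\Lambda_k}e^{T\tilde H_T(s,\vec x;r,\vec z)+T\tilde H_T(r,\vec z;t,\vec y)}\Delta(\vec z)^2\,d\vec z.
\end{equation}
By continuity of $\tilde H_T$, we will need it only for countably many parameters.

\begin{proof}[Proof of Proposition \ref{prop:cont}]
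\emph{Step 1: a uniform bound.} Given $R,M\ge1$ and $\e\in(0,1]$, we claim that there is $A$ such that for large $T$, with probability at least $1-e^{-MT}$,
\begin{equation}\label{eq:apriori}
|\bar H_T(u)|\le A|u|+\e(1+|\vec x|+|\vec y|)\quad\text{for all $u\in U_k$ with $s,t\in[-R,R]$ and $|u|\ge1/T$}.
\end{equation}
Take a large $p\ge2(M+1)/\e$. For a cube $\mathcal Q$ and a point $u\in\mathcal Q$, in unscaled coordinates, Lemma \ref{lem:sup} gives
\[
\PP\Big(\sup_{\mathcal Q}|\log W|>\frac Cp|u|+\frac\e2(T+|\vec x|+|\vec y|)\Big)\le N(u)^pe^{-(M+1)(T+|\vec x|+|\vec y|)}.
\]
Summing over the cubes that meet $\{s,t\in[-RT,RT]\}$ proves the claim.

\emph{Step 2: exponential tightness.} Work on the event \eqref{eq:apriori}, and let
\[
\mathcal K:=\{u\in U_k:|s|,|t|,|\vec x|,|\vec y|\le R,\ |u|\ge1/R\}.
\]
On $\mathcal K$, we have $|\tilde H_T|\le B$ for some $B=B(A,R)$. Take $u=(s,\vec x;t,\vec y)$ and $u'=(s',\vec x';t,\vec y)$ in $\mathcal K$ within distance $\delta\le\eta/2$. Apply \eqref{eq:semigroup} to both, with $r=s+\eta$.

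If $\eta$ is small depending on $A$ and $R$, the term $\para$ of the short piece dominates the error in \eqref{eq:apriori}. Both integrands are then at most $e^{-T(B+|\vec z|)}\Delta(\vec z)^2$ for $|\vec z|>R+1$. For large $T$, this region contributes less than half of either integral. On $|\vec z|\le R+1$, we compare the two short pieces using \eqref{eq:tilde} and \eqref{eq:apriori}. This gives
\[
|H_T(u)-H_T(u')|\le4A\eta+C_R\,\e+C_R\,\delta\eta^{-2}+o(1).
\]
The right side can be made arbitrarily small by choosing $\e$, then $\eta$, then $\delta$. The terminal point is treated in the same way.

So, for each compact subset of $U$ and all $M,\e'>0$, there is $\delta$ such that the $\delta$-oscillation of $H_T$ on that set exceeds $\e'$ with probability at most $e^{-MT}$, for large $T$. With \eqref{eq:apriori} and the Arzel\`a--Ascoli theorem, this gives exponential tightness along any sequence $T\to\infty$. An exponentially tight sequence in a Polish space has a subsequence that satisfies the LDP with a good rate function \cite[Lemma 4.1.23]{DZ98}.

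\emph{Step 3: the identity \eqref{eq:comp}.} Let $I_*(e)<\infty$. Take $M>I_*(e)+1$, $\e=1$ and $R$ large. By \eqref{eq:transfer}, there are realizations $H_{T_n}\to e$, with $T_n\to\infty$, that satisfy \eqref{eq:apriori} and satisfy \eqref{eq:semigroup} at the given parameters. Laplace's method in \eqref{eq:semigroup} gives \eqref{eq:comp}, with large $\vec z$ controlled by \eqref{eq:apriori}.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:final}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:up}, $I_*$ is infinite outside $\{e_\rho:\cC(\rho)<\infty\}$. By Proposition \ref{prop:low}, $I_*(e_\rho)=\cC(\rho)$ on this set. So every subsequential rate function equals $I$, and Proposition \ref{prop:cont} gives the LDP as $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
Apply Varadhan's lemma \cite[Theorem 4.3.1]{DZ98}. Its moment condition follows from Lemma \ref{lem:mom} and H\"older's inequality.
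\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
(a) For a locally $H^1$ function $g\ge0$, let
\[
\Psi(g;\vec m):=\sum_{i=1}^nm_i\Big(g(x_i)-\frac t{24}-\frac{x_i^2}{2t}\Big)-\int\Big(\frac12(g')^2+\frac gt\Big),\qquad\tilde\gamma(t,\vec x,\vec m):=\sup_{g\ge0}\Psi(g;\vec m).
\]
By Theorem \ref{thm:line} and Varadhan's lemma, the limit is the supremum of $\sum_j\Psi(f_j;\vec m^{(j)})$ over $f_1\ge\dots\ge f_K\ge0$. Sorting $K$ arbitrary curves pointwise preserves the sum of the integrals. It does not decrease the remaining terms, because $m_i^{(j)}$ is nonincreasing in $j$. So the order constraint can be dropped, and the limit is $\sum_j\tilde\gamma(t,\vec x,\vec m^{(j)})$.

It remains to show $\tilde\gamma=\gamma$. For positive integers $m_i$, this follows from the case $K=1$ and \cite[Theorem 1.1]{Lin23}. After adding $t\sum_im_i/24$, both functions are multiplied by $\kappa^3$ under $(\vec x,\vec m)\mapsto(\kappa\vec x,\kappa\vec m)$; for $\tilde\gamma$, replace $g$ by $\kappa^2g(\cdot/\kappa)$. So they agree for positive rational $m_i$. The function $\tilde\gamma$ is finite and convex in $\vec m\in\RR^n$, hence continuous. In \eqref{eq:gamma}, the substitution $b_i=c_i-\sum_{l<i}m_l-m_i/2$ turns the constraint into $c_1\ge\dots\ge c_n$. By truncation, $\vec c$ can be restricted to a compact set, locally uniformly in $\vec m$. So $\gamma$ is continuous on $[0,\infty)^n$, and the two functions agree there.

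(b) By \eqref{eq:layers} and Varadhan's lemma, the limit is
\[
\sup_{a_1\ge\dots\ge a_k\ge0}\ t\sum_{j=1}^k\Big(p_ja_j-J(a_j)-\frac{p_j}{24}\Big).
\]
Summation by parts gives $\sum p_ja_j\le\sum\hat p_ja_j$, with equality if $a_j=a_{j+1}$ whenever $\hat p_j=\hat p_{j+1}$. The function $a\mapsto\hat p_ja-J(a)$ attains its maximum $(\hat p_j)_+^3/24$ at $a_j=(\hat p_j)_+^2/8$. This choice is ordered and satisfies the equality condition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shape}]
The first claim follows from \eqref{eq:layers}. For the second, it suffices to show that $I$ has a unique minimizer on the closed set $\{b_k(e;\ell)\ge at\}$, where $\ell=(0,0;t,0)$. A minimizer $e_\rho$ has $\cC(\rho)=ktJ(a)$ and $e_\rho(\ell^k)\ge kta$.

By Jensen's inequality, a path for $\ell^k$ that collects reward $kta'$ uses lanes of total cost at least $ktJ(a')$. So along a maximizing sequence of paths, the reward tends to $kta$ and the energy tends to $0$. It follows that every strip $[0,t]\times[-\delta,\delta]$ carries the whole cost of $\rho$, and hence so does $[0,t]\times\{0\}$. Then $\int_0^t\sum_{j\le k}\rho_j(r,0)\,dr\ge kta$, and the equality case of Jensen's inequality identifies $\rho$ at a.e.\ time.
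\end{proof}

\appendix
\section{Moment bounds}\label{app:mom}
We recall standard facts about non-intersecting bridges. Let $\Delta(\vec x):=\prod_{i<j}(x_j-x_i)$. The Harish-Chandra--Itzykson--Zuber formula says that $\det[\htk(\tau,y_j-x_i)]=\Delta(\vec x)\Delta(\vec y)\sg(\tau,\vec x,\vec y)$, where
\begin{equation}\label{eq:HC}
\sg(\tau,\vec x,\vec y):=c_k\tau^{-k^2/2}\int\exp\Big(-\frac{\|\mathrm{diag}(\vec x)-V\mathrm{diag}(\vec y)V^*\|_{\mathrm{HS}}^2}{2\tau}\Big)dV
\end{equation}
and $dV$ is the Haar probability measure on $k\times k$ unitary matrices. Under $\bP_u$, $X$ is Markov. With $(r_0,\vec z_0)=(s,\vec x)$ and $(r_{n+1},\vec z_{n+1})=(t,\vec y)$, the density of $(X(r_1),\dots,X(r_n))$ is
\begin{equation}\label{eq:fdd}
\frac1{\sg(t-s,\vec x,\vec y)}\prod_{i=0}^n\sg(r_{i+1}-r_i,\vec z_i,\vec z_{i+1})\prod_{i=1}^n\Delta(\vec z_i)^2.
\end{equation}
The center of mass of $X$ is a Brownian bridge with diffusivity $1/k$, independent of the differences $X_i-X_j$.

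\begin{proof}[Proof of Lemma \ref{lem:mom}]
Because of the independent center of mass, the density of each $X_i(r)$ is at most $\big(k(t-s)/((r-s)(t-r))\big)^{1/2}$, for all endpoints. By the Markov property,
\begin{equation}\label{eq:F}
\sup_{\vec z}\sr_n^{u,A}(\vec r,\vec z)\le F_n^u(\vec r):=k^{3n/2}|u|^{1/2}\prod_{i=0}^n(r_{i+1}-r_i)^{-1/2}.
\end{equation}
Also, $\int\sr_n^{u,A}d\vec z=k^n\bP_u(A)$. So $\|\sr_n^{u,A}\|_2^2\le\bP_u(A)\,C^n|u|^{n/2}/\Gamma(\frac{n+1}2)$. For a chaos series $Y$ with kernels $\mathsf y_n$ on the time simplices, Nelson's hypercontractivity gives
\begin{equation}\label{eq:hyper}
\|Y\|_p^2\le\sum_{n\ge0}(p-1)^n\|\mathsf y_n\|_2^2,\qquad p\ge2.
\end{equation}
Therefore
\begin{equation}\label{eq:WA}
\|W(u;A)\|_p^2\le e^{C(1+|u|)}\,\bP_u(A).
\end{equation}
This proves the bound for nonnegative powers.

For the rest we use Chen's theorem \cite[Theorem 1]{Che23}: if $\phi:\RR^N\to\RR$ is convex and Lipschitz and $g$ is a standard Gaussian vector, then $\Phi(p):=p^{-1}\log\EE e^{p\phi(g)}$, with $\Phi(0):=\EE\phi(g)$, is convex on $\RR$. Its application to negative moments of polymers appears in \cite{LX26}.

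Take an orthonormal basis $(\varphi_i)$ of $L^2([s,t]\times\RR)$ consisting of bounded continuous functions. Put $g_i:=\xi(\varphi_i)$ and $a_i(X):=\sum_l\int_s^t\varphi_i(r,X_l(r))\,dr$. By \eqref{eq:chaos},
\[
W_N:=\EE[W(u)\mid g_1,\dots,g_N]=\mathbf E_u\Big[\exp\sum_{i\le N}\Big(a_i(X)g_i-\frac12a_i(X)^2\Big)\Big].
\]
The same formula with an indicator shows that $W(u;A)\ge0$. The function $\phi=\log W_N$ is convex and Lipschitz in $g$, and it has $\Phi(1)=0$ and $\Phi(2)\le C(1+|u|)$. For $p<0$, convexity gives $\Phi(p)\ge(p-1)\Phi(2)$, so
\[
\EE[W_N^p]\le e^{Cp(p-1)(1+|u|)}.
\]
For $p\in(0,1)$, convexity gives $\Phi(p)\le(1-p)\Phi(0)$, which is \eqref{eq:convex} for $W_N$. Finally, $W_N\to W(u)$ almost surely, and all real moments of $W_N$ are bounded in $N$. So both inequalities pass to the limit.
\end{proof}

\section{A localization estimate}\label{app:loc}
Let $A_D$ be the event that every $X_i$ stays in the $D$-tube of its chord. We claim that
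\begin{equation}\label{eq:tube}
\bP_u(A_D^c)\le Ce^{-D^2/|u|},\qquad u\in U_k.
\end{equation}
Non-intersecting bridges are stochastically increasing in their endpoints \cite[Lemma 2.7]{CH14}. To bound upward deviations, we may therefore add $i|u|^{1/2}$ to $x_i$ and $y_i$. Independent bridges with these endpoints avoid each other with probability at least $c(k)>0$. So the probability of an upward deviation of size $D$ is at most $C\exp(-2(D-k|u|^{1/2})_+^2/|u|)$. Downward deviations are symmetric, and \eqref{eq:tube} follows.

\begin{proof}[Proof of Lemma \ref{lem:loc}]
For $u\in U_j$ with $j\le k$, put $W'(u):=W(Tu;A_{TD})$. This depends only on the noise in the $D$-tubes of the chords of $u$, dilated by $T$. By \eqref{eq:WA}, \eqref{eq:tube} and Lemma \ref{lem:mom},
\[
\PP\Big(\frac{W'(u)}{W(Tu)}\notin[\tfrac12,1]\Big)\le2\|W(Tu;A_{TD}^c)\|_2\,\|W(Tu)^{-1}\|_2\le\exp\Big(C_k(1+T|u|)-\frac{TD^2}{2|u|}\Big).
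\]
For admissible durations, this is $O(e^{-(M+1)T})$. Part (b) follows by using $W'$ in place of $W$ to define $Y_i'$, with an arbitrary constant value if $W'$ vanishes.

For (a), note that $\bP_{Tu}$ is the product of the laws $\bP_{Tu_i}$, conditioned on the blocks not meeting. They cannot meet on $A_{TD}$. So the restriction of $\bP_{Tu}$ to $A_{TD}$ is a constant times the product of the restricted laws, and the constant tends to $1$ by \eqref{eq:tube}. The blocks use disjoint parts of the noise, so \eqref{eq:chaos} factorizes as $W'(u)=(1+o(1))\prod_iW'(u_i)$. Apply the preceding estimate to $u$ and to each $u_i$.
\end{proof}

\end{document}
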